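\documentclass[a4paper,11pt]{article}
\usepackage[hmargin=2.8cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\HFB}{\mathrm{HFB}}
\newcommand{\BCS}{\mathrm{BCS}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\title{Derivation of BCS theory for Fermi systems\\ interacting near the Fermi surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

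\begin{document}
\maketitle

\begin{abstract}
We study spin-$1/2$ fermions in three dimensions, interacting within a shell of energy width $\omega_D$ around the Fermi surface. This is the model of Bardeen, Cooper and Schrieffer, without their restriction to pairs of zero total momentum. We prove that BCS theory becomes exact as $\omega_D/E_F\to0$, at every coupling and every temperature, uniformly in the volume. The free energy, the pair amplitude and the one-particle spectral measure of the many-body Gibbs state converge to the values given by the gap equation. For general two-body potentials acting in the shell we derive Hartree-Fock-Bogoliubov theory, both at equilibrium and for the dynamics of arbitrary quasi-free states. In this regime the pairing field is of leading order.
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a gas of spin-$1/2$ fermions on the torus $\Lambda=\mathbb R^3/L\mathbb Z^3$, with $L\ge1$. We measure energies from the Fermi level in units of the Debye energy $\omega_D$, and we choose the unit of length so that the Fermi velocity is $1$. A particle with momentum $k\in\Lambda^*=(2\pi/L)\mathbb Z^3$ then has energy
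\begin{equation}
\xi_k=\frac{|k|^2-k_F^2}{2k_F}\,,\qquad\text{with}\qquad \frac{k_F}2=\frac{E_F}{\omega_D}\,.
\end{equation}
In conventional superconductors this ratio is large. In the model of Bardeen, Cooper and Schrieffer \cite{BCS}, see also \cite{Gor}, particles attract each other only when their momenta lie in the shell
\begin{equation}
S=\{k\in\Lambda^*:\ |\xi_k|\le1\}\,,\qquad n=|S|\simeq \pi^{-2}L^3k_F^2\,.
\end{equation}
The other modes are free and decouple, so we omit them. The Hamiltonian is
\begin{equation}\label{eq:HBCS}
\cH_\BCS=\cH_0-\frac gn\sum_{\substack{k_1,\dots,k_4\in S\\ k_1+k_2=k_3+k_4}}a^*_{k_1\up}a^*_{k_2\dn}a_{k_3\dn}a_{k_4\up}+\frac g2\sum_{k\in S,\sigma}a^*_{k\sigma}a_{k\sigma}-\frac{gn}4\,,
\end{equation}
where $\cH_0=\sum_{k\in S,\sigma}\xi_k(a^*_{k\sigma}a_{k\sigma}-\frac12)$ and $g>0$. The last two terms remove the Hartree shift of the half-filled shell, which is conventionally included in $\xi_k$. The number $g/2$ is the usual dimensionless coupling $N(0)V$, and it is kept fixed as $k_F\to\infty$.

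BCS theory begins by discarding all the terms in (\ref{eq:HBCS}) with $k_1+k_2\ne0$. For the resulting \emph{reduced} Hamiltonian one finds a phase transition, and quasi-particles with energies $(\xi_k^2+\Delta^2)^{1/2}$. Below the critical temperature, $\Delta>0$ solves the gap equation
\begin{equation}\label{eq:gap}
1=\frac g2\int_0^1\frac{d\xi}{\sqrt{\xi^2+\Delta^2}}\,\tanh\frac{\sqrt{\xi^2+\Delta^2}}{2T}\,.
\end{equation}
The reduced Hamiltonian is of mean-field type: it moves a pair between any two points of the sample with the same amplitude. Its rigorous solution goes back to \cite{Bog,Haag,TW}, and a general theory of such models is given in \cite{BP}. Related results allow for the forward and exchange channels \cite{Leh}, or for pair hopping of large Kac range \cite{BPA}. In these works the mean-field form of the pairing interaction is part of the model. They do not estimate the discarded terms, which outnumber the retained ones by a factor proportional to the volume.

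A second line of research starts from the restriction to quasi-free states, that is, from Hartree-Fock-Bogoliubov (HFB) theory \cite{BLS}. The gap equation, the critical temperature and the emergence of Ginzburg-Landau and Gross-Pitaevskii theory are well understood in this framework \cite{HHSS,FHSS,HaSc,HS}. Its derivation from many-body quantum mechanics is a long-standing problem. For the dynamics, a first result was obtained by Marcantoni, Porta and Sabin \cite{MPS}, building on the derivation of the Hartree-Fock equation in \cite{BPS,BJPSS}. They consider $N$ fermions in a volume of order one, with a regular potential of strength $1/N$, and semiclassical initial data whose pairing matrix satisfies $\|\alpha\|_\HS^2\le CN^{2/3}$. In that scaling the pairing field has norm $O(N^{-1})$, against an effective Planck constant $N^{-1/3}$. Pairs are therefore transported by the flow, but they do not drive it to leading order. The equilibrium problem is left open in \cite{MPS}.

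On the basis of perturbation theory, one expects the terms discarded by BCS to be suppressed by the geometry of the Fermi surface, with $E_F/\omega_D$ acting as a large number of components \cite{FMRT,Sha}. Convergent expansions have been constructed in two dimensions at weak coupling, for temperatures above the transition \cite{DR,BGM}. We are not aware of a non-perturbative justification of this picture in the paired phase.

In this paper we give one. We prove the following statements, with errors that vanish as $k_F\to\infty$ uniformly in $L\ge1$. In particular, the thermodynamic limit may be taken first.
\begin{itemize}
\item[(a)] For every $g>0$ and $T\ge0$, the free energy per mode of $\cH_\BCS$ converges to the BCS free energy. The Gibbs state has the pair amplitude and the quasi-particle spectrum predicted by (\ref{eq:gap}). If $T$ is below the critical temperature and $L\ll k_F^{1/5}$, it has off-diagonal long-range order in the sense of Yang \cite{Yang}.
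\item[(b)] For any integrable or contact two-body potential acting in the shell, and in the presence of external fields, the free energy per mode is given by HFB theory.
\item[(c)] For the same interactions, the many-body evolution of any quasi-free state, pure or mixed, follows the time-dependent HFB equation. No semiclassical structure is needed, and the pairing field is of the same order as the kinetic energy.
\end{itemize}

The only small parameter in the proofs of (b) and (c) is the normalized additive energy of the shell,
\begin{equation}\label{eq:eps}
\eps=\frac1{n^3}\,\big|\{(k_1,\dots,k_4)\in S^4:\ k_1+k_2=k_3+k_4\}\big|\,,
\end{equation}
which is $O(1/k_F)$ because the Fermi surface is curved. The main step is an operator inequality, Proposition \ref{prp:corr}. It bounds the part of the interaction missed by Wick's rule by the fluctuations of fermionic bilinears, smoothed with a kernel whose squared Hilbert-Schmidt norm is $\eps n$. To prove it we bound the square of a cubic operator by an anticommutator. This device goes back to Bell \cite{Bell}, and it was used more recently in \cite{HO,Chr}. Here the anticommutator can be computed exactly, and it reproduces the local structure of the interaction. For the dynamics, we combine this inequality with the counting of quasi-particles of \cite{BPS,BJPSS,MPS}. At equilibrium, we suppress the fluctuations by weak random sources, in the spirit of the approximating Hamiltonian method \cite{BogJr}. We then minimize the HFB functional with a quantitative version of a concavity argument from \cite{BLS}.

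Our starting point is the Hamiltonian with Debye cutoff, which we do not derive from an electron-phonon coupling. We also do not prove long-range order in infinite volume at fixed $k_F$. There we obtain pair coherence up to distances that diverge with $k_F$.

Section \ref{sec:fock} fixes the notation and recalls HFB and BCS theory, and Section \ref{sec:main} contains the results. The correlation estimate is proved in Section \ref{sec:corr}. It is applied to the dynamics in Section \ref{sec:fluct} and to the free energy in Section \ref{sec:free}. In Section \ref{sec:proof} we prove the main result, Theorem \ref{thm:main}. The geometric properties of the shell are checked in Appendix \ref{app}.

\section{Fock space, quasi-free states and BCS theory}\label{sec:fock}

\subsection{Fock space}

We work on the fermionic Fock space over $\mathbb C^S\otimes\mathbb C^2$. A state is a density matrix $\rho$ commuting with the parity of the particle number. We write $\langle A\rangle_\rho=\tr\rho A$ and $\cS(\rho)=-\tr\rho\log\rho$. The free energy of a Hamiltonian $\cH$ is $F(\cH)=\min_\rho\{\langle\cH\rangle_\rho-T\cS(\rho)\}$. At $T=0$, the Gibbs state is the uniform mixture of the ground states.

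Define
\begin{equation}
c_{x\sigma}=\frac1{\sqrt n}\sum_{k\in S}e^{ik\cdot x}a_{k\sigma}\,,\qquad \hat n_{x\sigma}=c^*_{x\sigma}c_{x\sigma}\,,\qquad d\nu(x)=\frac n{L^3}\,dx\,.
\end{equation}
Then $\{c_{x\sigma},c^*_{y\sigma'}\}=\delta_{\sigma\sigma'}D(x-y)$, where $D(x)=n^{-1}\sum_{k\in S}e^{ik\cdot x}$. Since $S=-S$, the function $D$ is real and even, and $D(0)=1$. It is the kernel of the orthogonal projection $P$ in $L^2(\nu)$ onto the plane waves with momenta in $S$. Let $K$ be the operator on $L^2(\nu)$ with kernel $K(x,y)=D(x-y)^2$. Its eigenvalue on $e^{ip\cdot x}$ is
\begin{equation}
w(p)=\frac1n\,|\{k\in S:\ k+p\in S\}|\,.
\end{equation}
Hence
\begin{equation}\label{eq:K}
0\le K\le1\,,\qquad \int K(x,y)\,d\nu(y)=1\,,\qquad \tr K^2=\sum_{p\in\Lambda^*}w(p)^2=\eps n\,,
\end{equation}
and $\eps\le1$. For a scalar or operator-valued function $O_x$ on $\Lambda$, a momentum subscript denotes the Fourier coefficient $O_p=n^{-1}\int e^{-ip\cdot x}O_x\,d\nu(x)$. For an operator $A$ we write $|A|^2=A^*A$.

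The next lemma is proved in Appendix \ref{app}.

\begin{lemma}[Geometry of the shell]\label{lem:geo}
There are constants $C,c>0$ and $\ell_0\ge1$ such that, for all $k_F\ge C$ and $L\ge1$:
\begin{itemize}
\item[(i)] $n=\pi^{-2}L^3k_F^2(1+O(k_F^{-1/2}))$, and for every Lipschitz function $f$,
\[
\Big|\frac1n\sum_{k\in S}f(\xi_k)-\frac12\int_{-1}^1f(\xi)\,d\xi\Big|\le C\,\mathrm{Lip}(f)\,k_F^{-1/2}\,;
\]
\item[(ii)] $\eps\le C/k_F$;
\item[(iii)] $1-w(p)\ge c\min(|p|,1)$ for all $p\in\Lambda^*$, and $w(p)\ge1/2$ for $|p|\le1/\ell_0$.
\end{itemize}
\end{lemma}

For a finite signed measure $V$ on $\Lambda$, with total variation $\|V\|$, we set
\begin{equation}\label{eq:HV}
\cH_V=\frac12\sum_{\sigma,\sigma'}\int V(dr)\int d\nu(x)\;c^*_{x\sigma}c^*_{x+r,\sigma'}c_{x+r,\sigma'}c_{x\sigma}\,.
\end{equation}
This is the two-body potential $(L^3/n)V\simeq\pi^2k_F^{-2}V$, restricted to the shell. A \emph{quadratic Hamiltonian of size $A$} is a self-adjoint operator
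\[
\cQ=\sum_{i,j}h_{ij}a_i^*a_j+\frac12\sum_{i,j}(\Pi_{ij}a_i^*a_j^*+\mathrm{h.c.})+\mathrm{const}\,,\qquad \|h\|+\|\Pi\|\le A\,.
\]
We shall consider Hamiltonians $\cH=\cQ+\cH_V$. The model (\ref{eq:HBCS}) is of this form, with $V=-g\delta$ and $A=1+g/2$. Indeed,
\begin{equation}\label{eq:Hint}
\cH_\BCS=\cH_0+\cH_{\rm int}\,,\qquad \cH_{\rm int}=-g\int\big(\hat n_{x\up}-\tfrac12\big)\big(\hat n_{x\dn}-\tfrac12\big)\,d\nu(x)\,.
\end{equation}

\subsection{Quasi-free states and Hartree-Fock-Bogoliubov theory}

The generalized one-particle density matrix of a state $\rho$ is
\begin{equation}\label{eq:Gamma}
\Gamma_\rho=\begin{pmatrix}\omega&\alpha\\ \alpha^*&1-\overline\omega\end{pmatrix},\qquad \omega_{ij}=\langle a_j^*a_i\rangle_\rho\,,\quad \alpha_{ij}=\langle a_ja_i\rangle_\rho\,.
\end{equation}
We use the following standard facts \cite{BLS}. Every $0\le\Gamma\le1$ of this form belongs to a unique quasi-free state $\rho_\Gamma$, whose correlations are given by Wick's rule. This state is pure if and only if $\Gamma$ is a projection. It has the largest entropy among the states with $\Gamma_\rho=\Gamma$. The HFB energy and free energy are
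\begin{equation}
\cE(\Gamma)=\langle\cH\rangle_{\rho_\Gamma}\,,\qquad F^\HFB(\cH)=\min_\Gamma\{\cE(\Gamma)-T\cS(\rho_\Gamma)\}=\min_\rho\{\cE(\Gamma_\rho)-T\cS(\rho)\}\,.
\end{equation}
Let $\cH^\Gamma$ be the quadratic Hamiltonian whose expectation is the linearization of $\cE$ at $\Gamma$. It is obtained from $\cH$ by contracting one pair of fields of the quartic term in all possible ways. The HFB equation is $i\partial_t\rho_{\Gamma_t}=[\cH^{\Gamma_t},\rho_{\Gamma_t}]$. Equivalently,
\begin{equation}\label{eq:HFB}
i\partial_t\Gamma_t=[H(\Gamma_t),\Gamma_t]\,,\qquad H(\Gamma)=\begin{pmatrix}h_\Gamma&\Pi_\Gamma\\ \Pi_\Gamma^*&-\overline{h_\Gamma}\end{pmatrix},
\end{equation}
where $h_\Gamma$ and $\Pi_\Gamma$ are the coefficients of $\cH^\Gamma$. They contain the usual direct, exchange and pairing terms, restricted to the shell. Equation (\ref{eq:HFB}) is an ordinary differential equation on a compact set, so it is globally well posed.

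\subsection{The BCS free energy}

We introduce the self-adjoint pseudospin and spin densities $\hat\eta_x=(\hat\eta^1_x,\hat\eta^2_x,\hat\eta^3_x)$ and $\hat s_x=(\hat s^1_x,\hat s^2_x,\hat s^3_x)$ by
\begin{equation}
\begin{aligned}
\hat\eta^1_x+i\hat\eta^2_x&=c^*_{x\up}c^*_{x\dn}\,,&\hat\eta^3_x&=\tfrac12(\hat n_{x\up}+\hat n_{x\dn}-1)\,,\\
\hat s^1_x+i\hat s^2_x&=c^*_{x\up}c_{x\dn}\,,&\hat s^3_x&=\tfrac12(\hat n_{x\up}-\hat n_{x\dn})\,.
\end{aligned}
\end{equation}
Their expectations $\eta_x,s_x\in\mathbb R^3$ have length at most $1/2$. For $\cH=\cH_\BCS$, Wick's rule gives
\begin{equation}\label{eq:EBCS}
\cE(\Gamma_\rho)=\langle\cH_0\rangle_\rho-g\int\big(|\eta_x|^2-|s_x|^2\big)\,d\nu(x)\,.
\end{equation}

Let $\Phi(t)=T\log\big(2\cosh(\sqrt t/2T)\big)$ for $T>0$, and $\Phi(t)=\sqrt t/2$ for $T=0$. For $T>0$,
\begin{equation}\label{eq:Phi}
\Phi'(t)=\frac{\tanh(\sqrt t/2T)}{4\sqrt t}=\frac T2\sum_{j\in\mathbb Z}\frac1{t+(2j+1)^2\pi^2T^2}\,.
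\end{equation}
Thus $\Phi''<0$. The BCS free energy per mode is
\begin{equation}\label{eq:fBCS}
f_\BCS=\min_{\Delta\ge0}\Big\{\frac{\Delta^2}g-\int_{-1}^1\Phi(\xi^2+\Delta^2)\,d\xi\Big\}\,.
\end{equation}
The function being minimized is strictly convex in $\Delta^2$. From now on $\Delta$ denotes its unique minimizer, which is characterized by
\begin{equation}\label{eq:I}
I:=\int_{-1}^1\Phi'(\xi^2+\Delta^2)\,d\xi\le\frac1g\,,\qquad\text{with equality if }\Delta>0\,.
\end{equation}
The case of equality is the gap equation (\ref{eq:gap}). We have $\Delta>0$ exactly when $T<T_c$, where $T_c>0$ solves (\ref{eq:gap}) with $\Delta=0$. At $T=0$ one finds $\Delta=1/\sinh(2/g)$. We set $E_k=(\xi_k^2+\Delta^2)^{1/2}$.

\section{Main results}\label{sec:main}

Let $\langle\cdot\rangle$ be the Gibbs state of $\cH_\BCS$. The operator
\begin{equation}
b_p=\frac1n\sum_{k\in S:\ p-k\in S}a_{p-k\dn}\,a_{k\up}
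\end{equation}
is the Fourier coefficient of the pair field $c_{x\dn}c_{x\up}$. The one-particle spectral measure $\mu_k$ is the probability measure on $\mathbb R$ defined by
\begin{equation}
\big\langle\{e^{it\cH_\BCS}a_{k\up}e^{-it\cH_\BCS},a^*_{k\up}\}\big\rangle=\int e^{-itE}\,d\mu_k(E)\,.
\end{equation}
BCS theory predicts that it is
\begin{equation}
\mu_k^\BCS=\frac12\Big(1+\frac{\xi_k}{E_k}\Big)\delta_{E_k}+\frac12\Big(1-\frac{\xi_k}{E_k}\Big)\delta_{-E_k}\,,
\end{equation}
to be read as $\delta_0$ if $E_k=0$. We denote by $W_1(\mu,\mu')$ the supremum of $\int f\,d(\mu-\mu')$ over all $1$-Lipschitz functions $f$.

\begin{theorem}[Main result]\label{thm:main}
Let $g>0$ and $T\ge0$. There is a constant $C$, depending only on $g$ and $T$, such that the following holds for all $k_F\ge C$ and $L\ge1$.
\begin{itemize}
\item[(i)] (Free energy.)
\begin{equation}
\Big|\frac1nF(\cH_\BCS)-f_\BCS\Big|\le Ck_F^{-1/5}\,.
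\end{equation}
\item[(ii)] (Pair condensation.) For every $\ell\ge\ell_0$,
\begin{equation}\label{eq:cond}
\Big|\sum_{|p|\le1/\ell}\langle b_p^*b_p\rangle-\frac{\Delta^2}{g^2}\Big|\le C\big(k_F^{-1/10}+\ell\,k_F^{-1/5}\big)\,.
\end{equation}
\item[(iii)] (Quasi-particle spectrum.)
\begin{equation}\label{eq:spec}
\lim_{k_F\to\infty}\ \sup_{L\ge1}\ \frac1n\sum_{k\in S}W_1(\mu_k,\mu_k^\BCS)=0\,.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}\upshape
\begin{itemize}
\item[(i)] No symmetry-breaking field is used, and the coupling need not be small. The limiting free energy has the BCS phase transition at $T_c$.
\item[(ii)] For $\ell=\max(L,\ell_0)$, only $p=0$ contributes to (\ref{eq:cond}). The operator $\sqrt n\,b_0$ annihilates a normalized two-particle wave function. So, for $T<T_c$ and $L\ll k_F^{1/5}$, the two-particle density matrix has an eigenvalue of order $n$, the largest order possible for $2n$ modes \cite{Yang}. In larger boxes, (\ref{eq:cond}) says that the pair field is coherent on all scales $\ell\ll k_F^{1/5}$.
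\item[(iii)] By (\ref{eq:spec}), the average spectral weight in any closed subinterval of $(-\Delta,\Delta)$ tends to zero. This is the energy gap in the tunnelling density of states.
\end{itemize}
\end{remark}

The next two theorems concern general interactions.

\begin{theorem}[HFB theory at equilibrium]\label{thm:eq}
Let $\cH=\cQ+\cH_V$, with $\cQ$ quadratic of size $A$. There is a constant $C$, depending only on $A$ and $\|V\|$, such that for all $T\ge0$
\begin{equation}
0\le F^\HFB(\cH)-F(\cH)\le C(1+T)\,\eps^{1/5}n\,.
\end{equation}
\end{theorem}

\begin{theorem}[HFB dynamics]\label{thm:dyn}
Let $\cH(t)=\cQ(t)+\cH_V$, with $\cQ(t)$ any continuous family of quadratic Hamiltonians. Let $\rho_t$ solve $i\partial_t\rho_t=[\cH(t),\rho_t]$, where $\rho_0$ is any quasi-free state. Let $\Gamma_t$ solve (\ref{eq:HFB}) with $\Gamma_0=\Gamma_{\rho_0}$. Then, for a universal constant $C$ and all $t\in\mathbb R$,
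\begin{equation}\label{eq:dyn}
\|\Gamma_{\rho_t}-\Gamma_t\|_\HS^2\le2\eps n\,\big(e^{C\|V\||t|}-1\big)\,.
\end{equation}
\end{theorem}

\begin{remark}\upshape
\begin{itemize}
\item[(i)] The pairing matrix may have $\|\alpha\|_\HS^2$ of order $n$. By Lemma \ref{lem:geo}, the right-hand side of (\ref{eq:dyn}) is smaller than this by a factor $k_F^{-1}$, for times of order one.
\item[(ii)] For $L$ of order one the gas has $N\sim k_F^3$ particles, and $n\sim N^{2/3}$. The size of $\|\alpha\|_\HS$, the time scale and the $L^1$ norm of the potential are then the same as in \cite{MPS}. The difference is that we restrict the interaction to the shell, and in exchange its range may be as short as we like. This is what makes the pairing field of order one.
\item[(iii)] For $\cH_\BCS$ and initial data invariant under translations and spin rotations, (\ref{eq:HFB}) is Anderson's pseudospin equation \cite{And}:
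\[
\partial_t\mathbf t_k=2\Big(\xi_k\mathbf e_3-\frac gn\sum_{k'\in S}\mathbf t_{k'}\Big)\times\mathbf t_k\,.
\]
Here $\mathbf t^1_k+i\mathbf t^2_k$ is the expectation of $a^*_{k\up}a^*_{-k\dn}$, and $\mathbf t_k^3+\frac12$ is the mean occupation of $(k,\up)$ and $(-k,\dn)$. Theorem \ref{thm:dyn} thus derives the time-dependent BCS equation.
\item[(iv)] Theorems \ref{thm:eq} and \ref{thm:dyn} hold, with the same proofs, for any finite set of momenta $S=-S$ in any dimension, with $\eps$ given by (\ref{eq:eps}). We do not expect the exponent $1/5$ to be optimal.
\end{itemize}
\end{remark}

\section{The correlation estimate}\label{sec:corr}

\subsection{Majorana fields}

The self-adjoint linear combinations of the $a_{k\sigma}$ and $a^*_{k\sigma}$ form a real vector space $\cK$ of dimension $4n$. We write $\gamma(u)$ for the operator corresponding to $u\in\cK$, and define a scalar product by $\{\gamma(u),\gamma(v)\}=2(u,v)$. Both $\gamma$ and $(\cdot,\cdot)$ are extended complex-linearly to $\cK_{\mathbb C}$, whose Hermitian product is $\langle f,f'\rangle=(\bar f,f')$. Let $\gamma(u_1\wedge\dots\wedge u_j)$ be the signed average of $\gamma(u_1)\cdots\gamma(u_j)$ over all orderings. Set
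\begin{equation}
B(u,v)=i\gamma(u\wedge v)\,,\qquad q(u_1,u_2,u_3,u_4)=-\gamma(u_1\wedge u_2\wedge u_3\wedge u_4)\,.
\end{equation}
For unit vectors in $\cK$, these operators are self-adjoint with norm at most one. A generalized one-particle density matrix is equivalent to the real antisymmetric form $m(u,v)=\langle B(u,v)\rangle_\rho$. Wick's rule says that the expectation of $q$ in the corresponding quasi-free state is the Pfaffian
\[
\mathrm{Pf}\,m=m_{12}m_{34}-m_{13}m_{24}+m_{14}m_{23}\,,\qquad m_{ij}=m(u_i,u_j)\,.
\]

Define $e_x^1,\dots,e_x^4\in\cK$ by
\[
c_{x\up}=\tfrac12\big(\gamma(e_x^1)+i\gamma(e_x^2)\big)\,,\qquad c_{x\dn}=\tfrac12\big(\gamma(e_x^3)+i\gamma(e_x^4)\big)\,.
\]
Then $(e_x^a,e_y^b)=\delta_{ab}D(x-y)$. We call \emph{frame} a map $x\mapsto u_x=e^a_{x+r}$, with $a$ and $r$ fixed. Every frame satisfies
\begin{equation}\label{eq:frame}
(u_x,u_y)=D(x-y)\,,\qquad \int|u_x\rangle\langle u_x|\,d\nu(x)\le1\,.
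\end{equation}
Antisymmetrizing the product in (\ref{eq:HV}) gives
\begin{equation}\label{eq:HVq}
\cH_V=\frac18\sum_{a,b\in\{1,3\}}\int V(dr)\int d\nu(x)\;q\big(e_x^a,e_x^{a+1},e^b_{x+r},e^{b+1}_{x+r}\big)+\text{quadratic terms}\,.
\end{equation}
The operator $\cH_V$ depends on finitely many Fourier coefficients of $V$. By Carath\'eodory's theorem, we can replace $V$ by a finitely supported measure without changing $\cH_V$ and without increasing $\|V\|$. We do so from now on. We may also assume $V\ne0$.

\subsection{An anticommutator identity}

Fix a real antisymmetric form $m$ on $\cK$. Let $\widehat B(u,v)=B(u,v)-m(u,v)$, and
\begin{equation}
\Theta(u_1,u_2,u_3)=i\gamma(u_1\wedge u_2\wedge u_3)-m_{23}\gamma(u_1)-m_{31}\gamma(u_2)-m_{12}\gamma(u_3)\,.
\end{equation}
For vectors in $\cK$, the operator $\Theta$ is self-adjoint. We abbreviate $\widehat B_1=\widehat B(u_2,u_3)$, $\widehat B_2=\widehat B(u_3,u_1)$ and $\widehat B_3=\widehat B(u_1,u_2)$. Primes refer to a second triple $u_1',u_2',u_3'$.

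\begin{lemma}\label{lem:anti}
We have
\begin{equation}\label{eq:anti}
\{\Theta,\Theta'\}=\sum_{b,b'=1}^3(u_b,u'_{b'})\,\{\widehat B_b,\widehat B'_{b'}\}-4\det\big[(u_b,u'_{b'})\big]_{b,b'}\,.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $m=0$. Both sides are alternating and trilinear in each triple. We may therefore take both triples from one orthonormal basis, and we distinguish cases by the number of common vectors.

If the triples coincide, the identity reads $2=6-4$. If they are $(u_1,u_2,u_3)$ and $(u_1,u_2,u_4)$, both sides vanish, because two bilinears with exactly one common field anticommute. If they are $(u_1,u_2,u_3)$ and $(u_1,u_4,u_5)$, both sides equal $2B(u_2,u_3)B(u_4,u_5)$. If they are disjoint, both sides vanish.

For general $m$, expand both sides. The terms linear in $m$ agree because
\[
\{i\gamma(u_1\wedge u_2\wedge u_3),\gamma(v)\}=2\sum_{b=1}^3(u_b,v)B_b\,,
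\]
where $B_b$ is $\widehat B_b$ at $m=0$. The terms quadratic in $m$ agree by the anticommutation relations.
\end{proof}

\subsection{Bound on the correlations}

For two frames $u,v$, define the nonnegative operator
\begin{equation}
\cV_m(u,v)=\iint K(x,y)\,\widehat B(u_x,v_x)\widehat B(u_y,v_y)\,d\nu(x)d\nu(y)\,.
\end{equation}
With the probability measure $\pi=\frac12(\delta_0+|V|/\|V\|)$, let
\begin{equation}
\cV_m=\frac1{16}\sum_{a,b=1}^4\int\pi(dr)\;\cV_m(e^a_\cdot,e^b_{\cdot+r})\,.
\end{equation}

\begin{proposition}[Correlation estimate]\label{prp:corr}
Let $\cH=\cQ+\cH_V$, and let $m$ be the form associated with $\Gamma$. There is a universal constant $C$ such that:
\begin{itemize}
\item[(i)] for every state $\rho$ with $\Gamma_\rho=\Gamma$,
\begin{equation}\label{eq:corr1}
|\langle\cH\rangle_\rho-\cE(\Gamma)|\le C\|V\|\,\big(n\langle\cV_m\rangle_\rho\big)^{1/2}\,;
\end{equation}
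\item[(ii)] for every orthonormal family $(f_j)$ in $\cK_{\mathbb C}$,
\begin{equation}\label{eq:corr2}
\sum_j\big|[\cH-\cH^\Gamma,\gamma(f_j)]\big|^2\le C\|V\|^2\,\cV_m\,.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
Let $u_0,u_1,u_2,u_3$ be frames. Put $\Theta_x=\Theta(u_{1,x},u_{2,x},u_{3,x})$ and
\[
\Theta[f]=\int(u_{0,x},f)\,\Theta_x\,d\nu(x)\,.
\]
We claim that, for every orthonormal basis $(f_j)$ of $\cK_{\mathbb C}$,
\begin{equation}\label{eq:key}
\sum_j|\Theta[f_j]|^2\le3\sum_{1\le b<b'\le3}\cV_m(u_b,u_{b'})\,.
\end{equation}
The left-hand side equals $\iint D(x-y)\Theta_x\Theta_y\,d\nu d\nu$. Since $D$ is even, we can replace $\Theta_x\Theta_y$ by $\frac12\{\Theta_x,\Theta_y\}$ and apply Lemma \ref{lem:anti}. The determinant contributes
\[
-2\iint D(x-y)\det[(u_{b,x},u_{b',y})]\,d\nu d\nu\le0\,,
\]
because a product of Gram kernels is positive semidefinite. By symmetry under $(x,b)\leftrightarrow(y,b')$, the expectation of the remaining term in a vector $\psi$ is
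\[
\Big\|\sum_{b=1}^3\int u_{0,x}\otimes u_{b,x}\otimes\widehat B_{b,x}\psi\;d\nu(x)\Big\|^2\le3\sum_{b=1}^3\iint K(x,y)\,\langle\widehat B_{b,x}\psi,\widehat B_{b,y}\psi\rangle\,d\nu d\nu\,.
\]
Here we used (\ref{eq:frame}). This proves (\ref{eq:key}).

(i) For any four vectors we have $\frac i2[\gamma(u_0),i\gamma(u_1\wedge u_2\wedge u_3)]=q(u_0,u_1,u_2,u_3)$ and $\frac i2[\gamma(u),\gamma(v)]=B(u,v)$. Therefore
\[
\langle q(u_0,u_1,u_2,u_3)\rangle_\rho-\mathrm{Pf}\,m=\tfrac i2\big\langle[\gamma(u_0),\Theta(u_1,u_2,u_3)]\big\rangle_\rho\,.
\]
Insert frames, integrate over $x$, and expand $u_{0,x}$ in a real orthonormal basis $(f_j)$ of $\cK$. The absolute value of the result is
\[
\frac12\Big|\sum_{j=1}^{4n}\big\langle[\gamma(f_j),\Theta[f_j]]\big\rangle_\rho\Big|\le\Big(4n\sum_j\langle\Theta[f_j]^2\rangle_\rho\Big)^{1/2}\,.
\]
Quadratic terms do not contribute to $\langle\cH\rangle_\rho-\cE(\Gamma)$. So (\ref{eq:corr1}) follows from (\ref{eq:HVq}), (\ref{eq:key}) and the Cauchy-Schwarz inequality in $r$.

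(ii) Up to a constant, the mean-field part of $q=q(u_1,\dots,u_4)$ is
\[
q_m=\sum_{i<j}\mathrm{sgn}(i,j,k,l)\,m_{ij}B(u_k,u_l)\,,
\]
where $k<l$ are the other two indices. We have
\begin{equation}\label{eq:comm}
[q-q_m,\gamma(f)]=-2i\sum_{j=1}^4(-1)^{j-1}(u_j,f)\,\Theta\big((u_i)_{i\ne j}\big)\,.
\end{equation}
By multilinearity and antisymmetry it suffices to check this for orthonormal $u_i$, with $f=u_1$ or with $f$ orthogonal to all the $u_i$. In the second case both sides vanish. In the first, $q-q_m$ is $i\gamma(u_1)\Theta(u_2,u_3,u_4)$ plus terms that commute with $\gamma(u_1)$, and (\ref{eq:comm}) follows.

By (\ref{eq:HVq}) and (\ref{eq:comm}), the operator $[\cH-\cH^\Gamma,\gamma(f)]$ is an integral against $V$ of a sum of sixteen operators $\pm\frac i4\Theta[f]$. Now (\ref{eq:corr2}) follows from (\ref{eq:key}) and the Cauchy-Schwarz inequality.
\end{proof}

In what follows, $(\varphi_l)$ is the real trigonometric orthonormal basis of $L^2(\nu)$. It satisfies
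\begin{equation}\label{eq:basis}
K\varphi_l=w_l\varphi_l\,,\qquad\|\varphi_l\|_\infty\le\sqrt{2/n}\,,\qquad\sum_lw_l^2=\eps n\,,
\end{equation}
and only finitely many $w_l$ are nonzero.

\section{Growth of fluctuations}\label{sec:fluct}

In this section we prove Theorem \ref{thm:dyn}. We represent $\Gamma_\rho$ on $\cK_{\mathbb C}$ through $\langle\gamma(f)^*\gamma(f')\rangle_\rho=2\langle f,\Gamma_\rho f'\rangle$, so that $\Gamma_\rho+\overline{\Gamma_\rho}=1$. This differs from (\ref{eq:Gamma}) by a transposition and a change of basis, which preserve Hilbert-Schmidt norms.

We first reduce to pure states by the Araki-Wyss construction \cite{AW}, as in \cite{BJPSS}. On $(\cK\oplus\cK)_{\mathbb C}$, the operator
\[
\widetilde\Gamma=\begin{pmatrix}\Gamma&i\sqrt{\Gamma(1-\Gamma)}\\-i\sqrt{\Gamma(1-\Gamma)}&1-\Gamma\end{pmatrix}
\]
is a projection, and its complex conjugate is $1-\widetilde\Gamma$. It defines a pure quasi-free state that restricts to $\rho_\Gamma$ on the first summand. Let $\cH(t)$ involve only the fields of the first summand. Both evolutions then commute with the restriction, which does not increase Hilbert-Schmidt distances. The properties (\ref{eq:frame}) and (\ref{eq:corr2}) remain valid on the larger space. We may therefore assume that $\Gamma_0$, and hence $\Gamma_t$, is a projection.

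Let $\Gamma$ be a projection, with quasi-free vector $\Omega$, and let $(f_j)$ be an orthonormal basis of $\ker\Gamma$. The operators $d_j=\gamma(f_j)/\sqrt2$ satisfy the canonical anticommutation relations and annihilate $\Omega$. The number of quasi-particles is $\cN_\Gamma=\sum_jd_j^*d_j$. For every state $\rho$ we have $\tr\Gamma_\rho=\tr\Gamma$, and so
\begin{equation}\label{eq:HSN}
\|\Gamma_\rho-\Gamma\|_\HS^2\le2\,\tr\Gamma_\rho(1-\Gamma)=2\langle\cN_\Gamma\rangle_\rho\,.
\end{equation}

\begin{proposition}\label{prp:VN}
If $\Gamma$ is a projection with associated form $m$, then $\cV_m\le C(\cN_\Gamma+\eps n)$, with a universal constant $C$.
\end{proposition}

\begin{proof}
For $u\in\cK$ write $\gamma(u)=d(u)+d(u)^*$, with $d(u)=\gamma((1-\Gamma)u)$ and $d(u)^*=\gamma(\Gamma u)$. For a frame $u$ we have $\|d(u_x)\|\le1$ and, by (\ref{eq:frame}), $\int|d(u_x)|^2d\nu\le2\cN_\Gamma$. Given two frames, normal ordering yields $\widehat B(u_x,v_x)=i(X_x+Y_x^*)$, where
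\[
X_x=d(u_x)d(v_x)+d(u_x)^*d(v_x)-d(v_x)^*d(u_x)\,,\qquad Y_x=d(v_x)d(u_x)\,.
\]
Each monomial here ends with an annihilation operator. Hence $\int(|X_x|^2+|Y_x|^2)\,d\nu\le C\cN_\Gamma$. Let $X_l=\int\varphi_l(x)X_x\,d\nu$, and define $Y_l$ in the same way. Then
\[
\cV_m(u,v)\le2\sum_lw_l\,(X_l^*X_l+Y_lY_l^*)\,.
\]
In a suitable basis, $Y_l^*=\sum_j\lambda_jd^*_{2j-1}d^*_{2j}$. It follows that $[Y_l,Y_l^*]\le\sum_j|\lambda_j|^2=\|Y_l^*\Omega\|^2$. Moreover,
\[
\|Y_l^*\Omega\|^2\le8\Big\|\int\varphi_l(x)\,\Gamma u_x\otimes\Gamma v_x\,d\nu\Big\|^2\le8\Big\|\int\varphi_l(x)\,u_x\otimes v_x\,d\nu\Big\|^2=8w_l\,.
\]
Using $w_l\le1$, Parseval's identity and (\ref{eq:basis}), we get $\cV_m(u,v)\le C\cN_\Gamma+16\eps n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
The operator $\cN_t=\cN_{\Gamma_t}$ is transported by the quadratic evolution, that is, $i\partial_t\cN_t=[\cH^{\Gamma_t},\cN_t]$. Therefore $\partial_t\langle\cN_t\rangle_{\rho_t}=i\langle[\cH-\cH^{\Gamma_t},\cN_t]\rangle_{\rho_t}$. By (\ref{eq:corr2}) and Proposition \ref{prp:VN},
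\[
\big|\partial_t\langle\cN_t\rangle_{\rho_t}\big|\le2\sum_j\big|\langle d_j^*\,[\cH-\cH^{\Gamma_t},d_j]\rangle_{\rho_t}\big|\le C\|V\|\,\langle\cN_t\rangle_{\rho_t}^{1/2}\big(\langle\cN_t\rangle_{\rho_t}+\eps n\big)^{1/2}\,.
\]
Since $\langle\cN_0\rangle_{\rho_0}=0$, Gronwall's lemma gives $\langle\cN_t\rangle_{\rho_t}\le\eps n(e^{C\|V\||t|}-1)$. The claim follows from (\ref{eq:HSN}).
\end{proof}

\section{The free energy}\label{sec:free}

We prove Theorem \ref{thm:eq} in a slightly stronger form, which will also give access to correlation functions. Write $(\hat O^1,\dots,\hat O^6)=(\hat\eta,\hat s)$. In terms of $B^{ab}=B(e_x^a,e_x^b)$,
\begin{equation}\label{eq:etaB}
\begin{aligned}
4\hat\eta_x&=(-B^{14}-B^{23},\ B^{24}-B^{13},\ B^{12}+B^{34})\,,\\
4\hat s_x&=(B^{14}-B^{23},\ -B^{13}-B^{24},\ B^{12}-B^{34})\,.
\end{aligned}
\end{equation}
For numbers $t_i,t_i'\in[-1,1]$, define
\begin{equation}\label{eq:W}
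\cW=n\sum_{i=1}^6\sum_p\big(t_iw(p)+t_i'w(p)^2\big)\,|\hat O^i_p|^2\,.
\end{equation}
Let $W(\rho)$ be the same expression with $\hat O^i_p$ replaced by $\langle\hat O^i_p\rangle_\rho$.

\begin{proposition}\label{prp:low}
Let $\cH=\cQ+\cH_V$, with $\cQ$ of size $A$. There is a constant $C$, depending only on $A$ and $\|V\|$, such that
\begin{equation}
F(\cH+\cW)\ge\min_\rho\big\{\cE(\Gamma_\rho)-T\cS(\rho)+W(\rho)\big\}-C(1+T)\,\eps^{1/5}n\,.
\end{equation}
\end{proposition}

Theorem \ref{thm:eq} follows from the case $\cW=0$ and the variational bound $F\le F^\HFB$.

\begin{proof}
By continuity we may assume $T>0$. Let $j=(l,a,b,r)$, with $w_l\neq0$ and $r$ in the support of $\pi$. Put
\[
B_j=\int\varphi_l(x)\,B(e_x^a,e^b_{x+r})\,d\nu(x)\,,\qquad w_j=w_l\,,\qquad\pi_j=\pi(\{r\})/16\,.
\]
If $m$ is the form of the state $\rho$, then $\langle\cV_m\rangle_\rho=\sum_j\pi_jw_j\mathrm{Var}_\rho(B_j)=:v(\rho)$. By Bessel's inequality and (\ref{eq:basis}),
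\begin{equation}\label{eq:bessel}
\sum_j\pi_j\mathrm{Var}_\rho(B_j)\le n\,,\qquad\sum_j\pi_jw_j^2=\eps n\,.
\end{equation}
By (\ref{eq:etaB}) and $\pi(\{0\})\ge1/2$, we have $|\langle\cW\rangle_\rho-W(\rho)|\le Cv(\rho)$. Together with (\ref{eq:corr1}) and $v(\rho)\le n$, this gives
\begin{equation}\label{eq:approx}
\big|\langle\cH+\cW\rangle_\rho-\cE(\Gamma_\rho)-W(\rho)\big|\le C\sqrt{n\,v(\rho)}\,.
\end{equation}
We now construct states of nearly minimal free energy for which $v$ is small.

\emph{Step 1: double commutators.} Say that an operator has \emph{weight} at most $M$ if it is an integral of products of at most four fields $\gamma(u)$, with unit vectors $u\in\cK$, against a complex measure of total variation at most $M$. The weight bounds the norm.

Up to an additive constant, $\cH+\cW$ has weight at most $Cn$. For $\cQ$ this follows by diagonalization, and for $\cH_V$ from (\ref{eq:HV}). For $\cW$, write it as an integral of $\hat O^i_x\hat O^i_y$ against the kernels of $K$ and $K^2$. These kernels are nonnegative with total integral $n$, by (\ref{eq:K}).

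Next, $[B_j,\gamma(f)]=i\gamma(M_jf)$, where
\[
M_j=2\int\varphi_l(x)\big(|e_x^a\rangle\langle e^b_{x+r}|-|e^b_{x+r}\rangle\langle e_x^a|\big)\,d\nu(x)
\]
is real and antisymmetric. By (\ref{eq:frame}) and (\ref{eq:basis}), $\|M_j\|\le Cn^{-1/2}$, and so $\|M_j\|_\HS\le C$. The Leibniz rule gives, for every $X$ of weight at most $M$,
\begin{equation}\label{eq:dc}
\|[B_j,[X,B_j]]\|\le16\|M_j\|^2M\le CM/n\,.
\end{equation}

\emph{Step 2: random sources.} Let $0<\theta\le1$. Let $\zeta_j$ be independent centred Gaussian variables with variances $\theta^2\pi_jw_j^2/\eps$. Set $Z_\zeta=\sum_j\zeta_jB_j$ and $\cH_\zeta=\cH+\cW+Z_\zeta$, and let $\rho_\zeta$ be the Gibbs state of $\cH_\zeta$.

The operator $Z_\zeta$ is quadratic and traceless. Bringing the antisymmetric matrix $\sum_j\zeta_jM_j$ to normal form shows that its weight is at most
\[
M_\zeta:=\Big\|\sum_j\zeta_jM_j\Big\|_{\mathrm{tr}}\le2\sqrt n\,\Big\|\sum_j\zeta_jM_j\Big\|_\HS\,.
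\]
By independence and (\ref{eq:bessel}),
\begin{equation}\label{eq:Z}
\mathbb E\|Z_\zeta\|\le\mathbb EM_\zeta\le C\theta n\,.
\end{equation}
Let $\chi_j=-\partial_{\zeta_j}^2F(\cH_\zeta)\ge0$. Since $\partial_{\zeta_j}F(\cH_\zeta)=\langle B_j\rangle_{\rho_\zeta}$, Gaussian integration by parts gives
\begin{equation}\label{eq:chi}
\mathbb E\sum_j\pi_jw_j^2\chi_j=-\frac\eps{\theta^2}\,\mathbb E\langle Z_\zeta\rangle_{\rho_\zeta}\le\frac{C\eps n}\theta\,.
\end{equation}

\emph{Step 3: from susceptibilities to variances.} With $\kappa_j=\langle[B_j,[\cH_\zeta,B_j]]\rangle_{\rho_\zeta}$, we have
\begin{equation}\label{eq:FB}
\mathrm{Var}_{\rho_\zeta}(B_j)\le T\chi_j+\tfrac12\sqrt{\chi_j\kappa_j}\,.
\end{equation}
This is a weak form of the Falk-Bruch inequality \cite{FB}, and we recall its proof. Work in an eigenbasis of $\cH_\zeta$. Let $z,z'$ be two Gibbs probabilities and $\lambda=(z-z')/\log(z/z')$ their logarithmic mean. The quantities $\mathrm{Var}(B_j)$, $\chi_j$ and $\kappa_j$ are the sums of the squared moduli of the matrix elements of $B_j-\langle B_j\rangle$, with weights $(z+z')/2$, $\lambda/T$ and $T(z-z')^2/\lambda$, respectively. Since $(z+z')/2\le\lambda+|z-z'|/2$, the bound follows from the Cauchy-Schwarz inequality.

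By (\ref{eq:dc}) and (\ref{eq:Z}), $\mathbb E\kappa_j\le C$. Combining (\ref{eq:bessel}), (\ref{eq:chi}) and (\ref{eq:FB}), we obtain
\[
\mathbb E\sum_j\pi_jw_j^2\,\mathrm{Var}_{\rho_\zeta}(B_j)\le C(1+T)\frac{\eps n}\theta\,.
\]
The Cauchy-Schwarz inequality and (\ref{eq:bessel}) then give
\begin{equation}\label{eq:v}
\mathbb E\,v(\rho_\zeta)\le Cn\big((1+T)\eps/\theta\big)^{1/2}\,.
\end{equation}

\emph{Step 4: conclusion.} For every $\zeta$,
\[
F(\cH+\cW)\ge F(\cH_\zeta)-\|Z_\zeta\|\ge\langle\cH+\cW\rangle_{\rho_\zeta}-T\cS(\rho_\zeta)-2\|Z_\zeta\|\,.
\]
Apply (\ref{eq:approx}) and average over $\zeta$. By (\ref{eq:Z}) and (\ref{eq:v}), the total error is at most $Cn(\theta+(1+T)(\eps/\theta)^{1/4})$. The choice $\theta=\eps^{1/5}$ proves the claim.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

In this section $\cH=\cH_\BCS$ and $\delta=k_F^{-1/5}$. Constants may depend on $g$ and $T$, but not on $k_F$ or $L$. Recall that $\Delta>0$ when $T=0$. So in all cases $\Phi$ is smooth on $[\Delta^2,1+\Delta^2]$, with $\Phi'>0$ and $\Phi''<0$.

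\subsection{Minimization of the HFB functional}

We measure the deviation of a state from the BCS solution by
\begin{equation}
\cR(\rho)=\frac1n\int\Big(|s_x|^2+(\eta^3_x)^2+\big(|\eta_x|^2-\Delta^2/g^2\big)^2\Big)d\nu(x)+\sum_p(1-w(p))\,|\eta_p|^2\,.
\end{equation}

\begin{proposition}\label{prp:coer}
We have $F^\HFB(\cH)\le n(f_\BCS+Ck_F^{-1/2})$. Moreover, there is $c_0>0$ such that, for every state $\rho$,
\begin{equation}\label{eq:coer}
\cE(\Gamma_\rho)-T\cS(\rho)\ge n\big(f_\BCS+c_0\cR(\rho)-Ck_F^{-1/2}\big)\,.
\end{equation}
\end{proposition}

\begin{proof}
Let $d:\Lambda\to\mathbb R^3$ be bounded, and put $\hat d_i=Pd_iP$. In the Nambu variables $(a_{k\up},a^*_{-k\dn})$, the operator $\cH_0-2\int d\cdot\hat\eta\,d\nu$ is the second quantization of the traceless matrix
\[
\mathsf h_d=\xi\tau^3-\sum_{i=1}^3\hat d_i\tau^i\qquad\text{on }\mathbb C^S\otimes\mathbb C^2\,,
\]
where $\tau^i$ are the Pauli matrices. Its free energy is $-\tr\Phi(\mathsf h_d^2)$.

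For the upper bound, take its Gibbs state with $d=(\Delta,0,0)$. This state is quasi-free and has $s=0$, and $\mathsf h_d^2$ is the multiplier $E^2=\xi^2+\Delta^2$. Since $2\Delta\eta^1-g|\eta|^2\le\Delta^2/g$, formula (\ref{eq:EBCS}) gives $F^\HFB(\cH)\le n\Delta^2/g-2\sum_k\Phi(E_k^2)$. Lemma \ref{lem:geo}(i) completes the bound.

For the lower bound, given $\rho$, choose $d=g\eta$, so that $|d|\le g/2$. By (\ref{eq:EBCS}) and the Gibbs variational principle,
\begin{equation}\label{eq:lb}
\cE(\Gamma_\rho)-T\cS(\rho)\ge-\tr\Phi(\mathsf h_d^2)+\int\Big(\frac{|d|^2}g+g|s|^2\Big)d\nu\,.
\end{equation}
For $t\in[\Delta^2,1+\Delta^2]$ and $0\le t'\le(1+g/2)^2$, we have $\Phi(t')\le\Phi(t)+\Phi'(t)(t'-t)-c(t'-t)^2$. Expanding the trace in eigenbases of $\mathsf h_d^2$ and $E^2$ (Klein's inequality), we get
\begin{equation}\label{eq:klein}
\tr\Phi(\mathsf h_d^2)\le2\sum_k\Phi(E_k^2)+2\sum_k\Phi'(E_k^2)Z_{kk}-2c\|Z\|_\HS^2\,.
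\end{equation}
Here
\[
Z=\tfrac12\mathrm{tr}_{\mathbb C^2}(\mathsf h_d^2-E^2)=-\{\xi,\hat d_3\}+\sum_i\hat d_i^2-\Delta^2\,,
\]
and we used $\|\mathsf h_d^2-E^2\|_\HS^2\ge2\|Z\|_\HS^2$. Let $\|d\|^2=\sum_p|d_p|^2$ and $\sigma^2=\sum_p(1-w(p))|d_p|^2$. The diagonal of $Z$ is
\[
Z_{kk}=-2\xi_k(d_3)_{p=0}+\|d\|^2-\Delta^2-\sum_{p:\ k+p\notin S}|d_p|^2\,.
\]
The function $\xi\,\Phi'(\xi^2+\Delta^2)$ is odd, and $\Phi'(E_k^2)\ge c$. By Lemma \ref{lem:geo}(i), with $I$ as in (\ref{eq:I}),
\[
\frac2n\sum_k\Phi'(E_k^2)Z_{kk}\le I\,(\|d\|^2-\Delta^2)-c\sigma^2+Ck_F^{-1/2}\,.
\]
By (\ref{eq:I}), $(1/g-I)(\|d\|^2-\Delta^2)\ge0$. So (\ref{eq:lb}) and (\ref{eq:klein}) imply
\begin{equation}\label{eq:lb2}
\cE(\Gamma_\rho)-T\cS(\rho)\ge nf_\BCS+c\Big(n\sigma^2+\|Z\|_\HS^2+\int|s|^2d\nu\Big)-Cnk_F^{-1/2}\,.
\end{equation}

It remains to bound $\|Z\|_\HS$ from below. We compare $Z$ with the operator $Z'=(-2d_3\xi+|d|^2-\Delta^2)P$ on $L^2(\nu)$, in which $\xi$ acts first. We have $\|(1-P)d_iP\|_\HS^2\le n\sigma^2$, and
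\[
d_i^2P-\hat d_i^2=d_i(1-P)d_iP+(1-P)d_iPd_iP\,,\qquad \{\xi,\hat d_3\}-2d_3\xi P=[\xi,\hat d_3]-2(1-P)d_3P\xi\,.
\]
For $k,k+p\in S$ we have $|\xi_{k+p}-\xi_k|\le2\min(|p|,1)$. Lemma \ref{lem:geo}(iii) therefore gives $\|[\xi,\hat d_3]\|_\HS^2\le Cn\sigma^2$. Altogether, $\|Z-Z'\|_\HS^2\le Cn\sigma^2$. Finally, by Lemma \ref{lem:geo}(i),
\begin{align*}
\|Z'\|_\HS^2&=\frac1n\sum_{k\in S}\int\big(-2d_3\xi_k+|d|^2-\Delta^2\big)^2d\nu\\
&=\int\Big(\frac43d_3^2+(|d|^2-\Delta^2)^2\Big)d\nu+O(nk_F^{-1/2})\,.
\end{align*}
Together with (\ref{eq:lb2}) and $d=g\eta$, this proves (\ref{eq:coer}).
\end{proof}

Theorem \ref{thm:main}(i) follows from Proposition \ref{prp:coer}, Theorem \ref{thm:eq} and Lemma \ref{lem:geo}(ii).

\subsection{Pair condensation}

Let $\Sigma_i(p)=\langle|\hat O^i_p|^2\rangle$, in the Gibbs state of $\cH$.

\begin{proposition}\label{prp:Sigma}
We have
\begin{gather}
\sum_pw(p)(1-w(p))\sum_{i=1}^6\Sigma_i(p)\le C\delta\,,\qquad\sum_pw(p)\sum_{i=3}^6\Sigma_i(p)\le C\delta\,,\label{eq:S1}\\
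\Big|\sum_pw(p)\big(\Sigma_1(p)+\Sigma_2(p)\big)-\frac{\Delta^2}{g^2}\Big|\le C\delta^{1/2}\,.\label{eq:S2}
\end{gather}
\end{proposition}

\begin{proof}
For any $\cW$ as in (\ref{eq:W}), the variational principle gives $\langle\cW\rangle\ge F(\cH+\cW)-F(\cH)$. By Propositions \ref{prp:low} and \ref{prp:coer},
\begin{equation}\label{eq:Wb}
\frac1n\langle\cW\rangle\ge\min_\rho\Big\{c_0\cR(\rho)+\frac1nW(\rho)\Big\}-C\delta\,.
\end{equation}
We may assume $c_0\le1$. First take $t_i=-c_0$ and $t_i'=c_0$ for all $i$. Then take $t_i=-c_0$ for $i\ge3$, and all other coefficients zero. In both cases $W(\rho)\ge-c_0n\cR(\rho)$, and (\ref{eq:S1}) follows.

Now take $t_1=t_2=\pm t$, with $0<t\le c_0/2$, and all other coefficients zero. From the definition of $\cR$,
\[
\Big|\sum_pw(p)\big(|\eta^1_p|^2+|\eta^2_p|^2\big)-\frac{\Delta^2}{g^2}\Big|\le\cR(\rho)^{1/2}+\cR(\rho)\,.
\]
The minimum in (\ref{eq:Wb}) is therefore at least $\pm t\Delta^2/g^2-Ct^2$. Dividing by $t$ and choosing $t=c_0\delta^{1/2}/2$ gives (\ref{eq:S2}).
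\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
By Lemma \ref{lem:geo}(iii), $1-w(p)\ge c/\ell$ for $|p|>1/\ell$, and $w(p)\ge1/2$ for $|p|\le1/\ell$. So (\ref{eq:S1}) gives
\[
\sum_{|p|>1/\ell}w\,(\Sigma_1+\Sigma_2)\le C\ell\delta\,,\qquad\sum_{|p|\le1/\ell}(1-w)(\Sigma_1+\Sigma_2)\le C\delta\,.
\]
With (\ref{eq:S2}), this proves (\ref{eq:cond}) with $\Sigma_1+\Sigma_2$ in place of $\langle b_p^*b_p\rangle$. Since $b_p=\hat\eta^1_p-i\hat\eta^2_p$ and $b_{-p}^*=\hat\eta^1_p+i\hat\eta^2_p$, we have
\[
2\big(\Sigma_1(p)+\Sigma_2(p)\big)=\langle b_p^*b_p+b_{-p}b_{-p}^*\rangle\,.
\]
Finally, $\|[b_p,b_p^*]\|\le1/n$, and there are at most $CL^3\le Cnk_F^{-2}$ momenta with $|p|\le1/\ell$.
\end{proof}

\subsection{The quasi-particle spectrum}

We prove Theorem \ref{thm:main}(iii) along an arbitrary sequence with $k_F\to\infty$ and $L\ge1$. We derive three sum rules for $\mu_k$, and then show that they force asymptotic equality in Jensen's inequality. By (\ref{eq:Hint}),
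\[
[a_{k\up},\cH]=\xi_ka_{k\up}-gJ_k\,,\qquad J_k=\frac1{\sqrt n}\int e^{-ik\cdot x}\,c_{x\up}\big(\hat n_{x\dn}-\tfrac12\big)\,d\nu(x)\,.
\]
The Gibbs state is invariant under spin flip and under the reflection $k\mapsto-k$.

\paragraph{First moment.} We have $\{J_k,a^*_{k\up}\}=(\hat\eta^3-\hat s^3)_{p=0}$. Its expectation is $O(\delta^{1/2})$, by (\ref{eq:S1}). Hence, uniformly in $k$,
\begin{equation}\label{eq:M1}
\int E\,d\mu_k=\xi_k+o(1)\,,\qquad\int E^2\,d\mu_k=\xi_k^2+g^2\langle\{J_k,J_k^*\}\rangle+o(1)\,.
\end{equation}

\paragraph{Second moment.} Let $\Theta_x^a=i\gamma(e_x^a)\gamma(e_x^3)\gamma(e_x^4)$ for $a=1,2$. Then $c_{x\up}(\hat n_{x\dn}-\frac12)=\frac14(\Theta_x^1+i\Theta_x^2)$. Average $\langle\{J_k,J_k^*\}\rangle$ over $\pm k$. The mixed terms are antisymmetric in $x,y$ and drop out, so
\[
\langle\{J_k,J_k^*\}\rangle=\frac1{16n}\sum_{a=1,2}\iint\cos(k\cdot(x-y))\,\langle\{\Theta_x^a,\Theta_y^a\}\rangle\,d\nu d\nu\,.
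\]
Apply Lemma \ref{lem:anti} with $m=0$. The determinant gives $-4D(x-y)^3$, whose contribution is nonpositive. The Fourier coefficients of $\cos(k\cdot x)D(x)$ are $\vartheta_k(p)/n$, where $\vartheta_k(p)=\frac12(1_S(k+p)+1_S(k-p))$. We obtain
\[
\langle\{J_k,J_k^*\}\rangle\le\frac18\sum_p\vartheta_k(p)\big\langle|B_p^{13}|^2+|B_p^{14}|^2+|B_p^{23}|^2+|B_p^{24}|^2+2|B_p^{34}|^2\big\rangle\,.
\]
Spin flip gives $\langle|B_p^{34}|^2\rangle=\langle|B_p^{12}|^2\rangle$. By (\ref{eq:etaB}), the right-hand side is then $\sum_p\vartheta_k(p)\sum_{i=1}^6\Sigma_i(p)$. Moreover,
\[
\frac1n\sum_{k\in S}|\vartheta_k(p)-w(p)|\le2w(p)(1-w(p))\,.
\]
Proposition \ref{prp:Sigma} and (\ref{eq:M1}) now imply
\begin{equation}\label{eq:M2}
\frac1n\sum_{k\in S}\Big(\int E^2\,d\mu_k-E_k^2\Big)_+\longrightarrow0\,.
\end{equation}

\paragraph{Energy.} Let $G(t)=4t\Phi'(t)$. Thus $G(E^2)=E\tanh(E/2T)$, and $G(E^2)=|E|$ at $T=0$. In an eigenbasis of $\cH$ one sees that $\int G(E^2)\,d\mu_k=\langle[[a_{k\up},\cH],a^*_{k\up}]\rangle$. Summing over $k$ and using spin flip, we obtain a sum rule of Galitskii-Migdal type \cite{GM}:
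\[
\sum_{k\in S}\int G(E^2)\,d\mu_k=-\langle\cH_0+2\cH_{\rm int}\rangle\,.
\]
To evaluate the right-hand side, consider the concave function
\[
\kappa\mapsto n^{-1}F\big((1+\kappa)\cH_0+(1+2\kappa)\cH_{\rm int}\big)\,,\qquad|\kappa|<1/4\,.
\]
It has $n^{-1}\langle\cH_0+2\cH_{\rm int}\rangle$ as a supergradient at $\kappa=0$. By Theorem \ref{thm:main}(i), applied with rescaled $g$ and $T$, it converges pointwise to
\[
\min_{\Delta'\ge0}\Big\{\frac{\Delta'^2}{g(1+2\kappa)}-\int_{-1}^1\Phi\big((1+\kappa)^2\xi^2+\Delta'^2\big)\,d\xi\Big\}\,.
\]
The minimizer at $\kappa=0$ is unique, so the limit is differentiable there. By (\ref{eq:I}), its derivative is
\[
-\frac{2\Delta^2}g-2\int_{-1}^1\xi^2\,\Phi'(\xi^2+\Delta^2)\,d\xi=-\frac12\int_{-1}^1G(\xi^2+\Delta^2)\,d\xi\,.
\]
The supergradients converge to this derivative. With Lemma \ref{lem:geo}(i), we get
\begin{equation}\label{eq:M3}
\frac1n\sum_{k\in S}\Big(\int G(E^2)\,d\mu_k-G(E_k^2)\Big)\longrightarrow0\,.
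\end{equation}

\paragraph{Conclusion.} By (\ref{eq:Phi}) for $T>0$, and directly for $T=0$, we have $G'>0$ and $G''<0$. Hence, for all $t\ge0$ and $k\in S$,
\[
c\min\big(|t-E_k^2|,\,|t-E_k^2|^2\big)\le G(E_k^2)-G(t)+G'(E_k^2)(t-E_k^2)\,,\qquad0\le G'(E_k^2)\le C\,.
\]
Put $t=E^2$, integrate against $\mu_k$ and average over $k$. By (\ref{eq:M2}) and (\ref{eq:M3}),
\begin{equation}\label{eq:final}
\frac1n\sum_{k\in S}\int|E^2-E_k^2|\,d\mu_k\longrightarrow0\,.
\end{equation}
Let $f$ be $1$-Lipschitz, and let $f_k$ be the affine function that agrees with $f$ at $\pm E_k$ (constant if $E_k=0$). It is also $1$-Lipschitz, and $\int f\,d\mu_k^\BCS=f_k(\xi_k)$. Furthermore,
\[
|f(E)-f_k(E)|\le2\big||E|-E_k\big|\le2|E^2-E_k^2|^{1/2}\,.
\]
Therefore
\[
W_1(\mu_k,\mu_k^\BCS)\le2\int|E^2-E_k^2|^{1/2}\,d\mu_k+\Big|\int E\,d\mu_k-\xi_k\Big|\,.
\]
By (\ref{eq:M1}) and (\ref{eq:final}), the average over $k$ tends to zero. This proves (\ref{eq:spec}), and with it Theorem \ref{thm:main}. \qed

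\appendix

\section{Geometry of the shell}\label{app}

Here we prove Lemma \ref{lem:geo}.

(i) We use Landau's classical estimate, see \cite{Hla}: for $R\ge1$, the number of points of $\mathbb Z^3$ in the open or closed ball of radius $R$ centred at the origin is $\frac{4\pi}3R^3+O(R^{3/2})$. For $|u|\le1$, the set $\{\xi_k\le u\}$ is a ball of radius $r$, with $r^3=k_F^3+3k_F^2u+O(k_F)$. Hence, uniformly in $|u|\le1$ and $L\ge1$,
\begin{equation}\label{eq:count}
|\{k\in S:\ \xi_k\le u\}|=\frac{L^3k_F^2}{2\pi^2}\big(u+1+O(k_F^{-1/2})\big)\,.
\end{equation}
Part (i) follows by integration by parts.

(ii) Points of $S$ satisfy $\big||k|-k_F\big|\le2$. The lattice cube centred at a point of $\Lambda^*$ lies within distance $6$ of that point. So, for $p\neq0$,
\[
n\,w(p)\le\Big(\frac L{2\pi}\Big)^3\,\mathrm{vol}\big\{k\in\mathbb R^3:\ \big||k|-k_F\big|\le8\,,\ \big||k+p|-k_F\big|\le8\big\}\,.
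\]
In the coordinates $r_1=|k|$ and $r_2=|k+p|$, the volume element is $2\pi r_1r_2|p|^{-1}dr_1dr_2$. The volume is therefore at most $Ck_F^2/|p|$, and
\begin{equation}\label{eq:w}
w(p)\le\frac C{1+|p|}\,.
\end{equation}
Since $w(p)=0$ for $|p|>3k_F$, we get $\eps n=\sum_pw(p)^2\le CL^3k_F$. Thus $\eps\le C/k_F$.

(iii) The function $1-w(p)=|S\triangle(S+p)|/2n$ is subadditive in $p$. By (\ref{eq:w}), there is $R_0\ge1$ such that $w(p)\le1/2$ for $|p|\ge R_0$. For $p\ne0$, let $j=\lceil R_0/|p|\rceil$. Then
\[
1-w(p)\ge\frac{1-w(jp)}j\ge\frac1{2j}\ge c\min(|p|,1)\,.
\]
For the last claim, let $|p|\le1/2$ and $k\in S$. Then $|\xi_{k+p}-\xi_k|\le2|p|$, so $k+p\notin S$ forces $|\xi_k|>1-2|p|$. By (\ref{eq:count}), $1-w(p)\le C(|p|+k_F^{-1/2})$. This is at most $1/2$ for $|p|\le1/\ell_0$, provided $\ell_0$ and $k_F$ are large enough. \qed

\end{document}
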